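\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.6em}{0.6em}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}

\title{Instability of solitary BGK waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study solitary waves of the Vlasov--Poisson system in a plasma whose distribution far from the wave is Maxwellian, or any other decreasing function of the energy. We prove that every one-dimensional solitary wave of an electron--ion plasma is linearly unstable, whatever its amplitude, shape and trapped particles. In higher dimensions the same holds for all waves that are even in the velocity. With immobile ions, we prove the transverse instability of every standing electron hole and of two explicit classes of moving holes. For standing waves of class $C^2$ these instabilities are nonlinear. Earlier instability theorems for solitary waves assumed that the surrounding plasma is itself unstable. The proofs use a continuity argument for dispersion operators and two moving kernel formulae for the translation mode.
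\end{abstract}

\section{Introduction}

\textbf{Preliminaries.} \ A collisionless electrostatic plasma in $\R^d$ consists of finitely many species $s$, with charges $q_s\neq0$, masses $m_s>0$ and distributions $f_s(t,x,v)\geq0$. With $a_s=q_s/m_s$, they obey the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf_s+v\cdot\nabla_xf_s-a_s\nabla\Phi\cdot\nabla_vf_s=0,\qquad
-\Delta\Phi=\rho_b+\sum_sq_s\int f_s\,dv .
\end{equation}
The constant $\rho_b$, possibly zero, is the charge density of an immobile background. We fix a neutral ambient state $f_s=\mu_s(|v|^2/2)$, where $\mu_s\in C^1[0,\infty)$, $\mu_s'<0$, and $\mu_s,\mu_s'$ decay faster than any power.

A \emph{solitary wave} is a solution $f_s^0(x-ct,v)$, $\phi(x-ct)$ of (\ref{VP}), with $f_s^0$ Lipschitz and $0\not\equiv\phi\in C^2$, such that for every $N$
\begin{equation}\label{decay}
\sum_{|\alpha|\leq2}|\partial^\alpha\phi|+\jv^N\sum_{|\alpha|\leq1}
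\bigl|\partial_{x,v}^\alpha\bigl(f_s^0-\mu_s(|v|^2/2)\bigr)\bigr|\leq C_N\langle x\rangle^{-d-1}.
\end{equation}
Here $\jv=(1+|v|^2)^{1/2}$. The potential may have any number of humps, and $f_s^0$ need not be a function of the particle energy. The following facts are known.

(P1) (\cite{bgk}, \cite{schamel}, \cite{stz}) For $d=1$ there is an infinite-dimensional family of solitary waves, because the distribution of trapped particles can be prescribed rather freely. These Bernstein--Greene--Kruskal (BGK) waves model the electron and ion holes seen in space and laboratory plasmas (\cite{hutch-review}).

(P2) (\cite{penrose}) The ambient state has no growing mode.

(P3) (\cite{gs1}, \cite{lin01}, \cite{lin05}) Periodic BGK waves with distributions depending on the energy are linearly and nonlinearly unstable under perturbations of twice the period. Some small ones are spectrally stable under perturbations of the same period (\cite{guo-lin}).

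(P4) (\cite{gs2}, for a relativistic model) A solitary BGK wave is unstable if its homogeneous state at infinity is unstable.

By (P2), the mechanism of (P4) is absent in a Maxwellian plasma, and the period doubling of (P3) has no counterpart for a single pulse. Whether solitary waves in a stable plasma are stable is a question going back to \cite{bgk}, and we know of no theorem that decides it. Simulations and physical arguments suggest two instabilities. A slow electron hole accelerates itself by reflecting ions (\cite{es}, \cite{hutch21}). A planar hole in more than one dimension bends and breaks up (\cite{mn}, \cite{mrce}, \cite{hutch18}). We prove both.

The second one concerns \emph{electron holes with immobile ions}: there is one species, with $q=-1$, $m=1$, and $\rho_b=1$. Let $M(v)=(2\pi)^{-1/2}\ee^{-v^2/2}$. In its own frame, a hole of speed $c$ is a steady solution in $d=1$ for which $\phi>0$ is even, $\phi'<0$ on $(0,\infty)$, $\phi(\infty)=0$, and, with $e=v^2/2-\phi(x)$,
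\begin{equation}\label{hole}
f^0=M(w+c),\quad w=\sgn(v)\sqrt{2e},\quad\text{if }e>0;\qquad f^0=F(e)\quad\text{if }e\leq0 .
\end{equation}
The trapped distribution $F\geq0$ is Lipschitz on $[-\phi(0),0]$, with $F(0)=M(c)$. Put
\begin{equation}\label{W}
W(z)=\int_0^\infty t\,\ee^{-t^2/2-zt}\,dt .
\end{equation}
We assume $|c|<c_*$, where $c_*\approx1.307$ is the positive zero of $\re W(iy)$. There are no such holes for $|c|>c_*$.

\textbf{Main results.} \ Our first theorem requires no smallness and no spectral hypothesis.

\begin{theorem}\label{T1}
(i) Let $d=1$, and suppose that there are mobile species of both signs. Then every solitary wave has $c=0$ and is linearly unstable.

(ii) Let $d\geq2$. Then every solitary wave has $c=0$. It is linearly unstable if the $f_s^0$ are even in $v$, and in particular if it is spherically symmetric.

In both cases the linearized system (\ref{lin}) has a solution $\ee^{\lambda t}(g_s,E)$ with $\lambda>0$, $0\neq E\in H^1$, and $\jv^Ng_s\in L^2$ for all $N$.
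\end{theorem}

The Appendix gives smooth examples in every dimension. Next, regard an electron hole as the planar solution $f^0(x_1,v_1)M(v_2)$ in two dimensions. Further Maxwellian factors give the same result in any higher dimension.

\begin{theorem}\label{T2}
Consider an electron hole (\ref{hole}) that satisfies one of the following conditions:

(a) $c=0$;

(b) $F$ is nondecreasing, and $\displaystyle\frac{|\phi'(x)|}{\sqrt{\phi(x)}}\int_0^x\frac{dy}{\sqrt{\phi(y)}}<4$ for all $x>0$;

(c) $F$ is nondecreasing, and $F(-\phi(0))\geq\max\{1-c^2,\frac45\}\,F(0)$.

\noindent Then there is $k_0>0$ such that for every $k\in(0,k_0)$ the planar hole has a growing mode with potential $\ee^{\lambda t+ikx_2}\varphi(x_1)$, where $\lambda>0$ and $0\neq\varphi\in H^2(\R)$.
\end{theorem}

The inequality in (b) is unchanged by rescaling $\phi$ or $x$. It holds for the usual profiles $\operatorname{sech}^2x$ and $\operatorname{sech}^4x$, for which the left side is at most $4\tanh^2x$. Conditions (a) and (c) together cover, at each speed, all sufficiently shallow holes with nondecreasing $F$, whatever their shape.

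\begin{theorem}\label{T3}
Take a wave shown to be unstable in Theorem \ref{T1}, or a hole as in Theorem \ref{T2}(a) on the domain $\R\times(\R/\frac{2\pi}k\mathbf{Z})$ with $0<k<k_0$. Suppose that $f_s^0\in C^2$ and that $\jv^N\nabla^2f_s^0$ is bounded for every $N$. Then there exist $\varepsilon_0>0$, a field $E_*\in\nabla C_c^\infty$ and a sequence $\delta_l\to0$ such that the solutions of (\ref{VP}) with data
\[
f_s(0,x,v)=f_s^0\bigl(x,v-\delta_la_sE_*(x)\bigr),\qquad\Phi(0)=\phi,
\]
exist on intervals $[0,t_l]$, with $t_l=O(|\log\delta_l|)$, and satisfy
\[
\|\nabla\Phi(t_l)-\nabla\phi\|_{L^2}\geq\varepsilon_0,\qquad
\sup_{t\leq t_l}\Bigl\|\sum_sq_s\int vf_s(t)\,dv\Bigr\|_{L^2}\geq\varepsilon_0 .
\]
\end{theorem}

No translate of the wave carries any current, so the second inequality gives orbital instability.

Three cases are not settled here: moving holes that satisfy neither (b) nor (c), waves in $d\geq2$ that are not even in $v$, and the nonlinear instability of moving holes, whose distributions are only H\"older continuous at $e=0$.

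\textbf{Comments and ideas of the proof.} \ The strategy is the one used by Lin \cite{lin-water} for large solitary water waves, where the energy is also strongly indefinite. One reduces the growing mode problem to a family of nonlocal dispersion operators $\A^\lambda$ and compares their spectra for small and large $\lambda$. At $\lambda=0$ translation invariance produces a kernel, and a \emph{moving kernel formula} tells in which direction it moves. For plasmas, dispersion operators go back to Lewis and Symon \cite{ls}, and the continuity argument to \cite{lin01}. In \cite{lin01} the limiting operator already has a negative direction. For a solitary wave we obtain the negative direction from the kernel.

For water waves the kernel moves at order $\lambda^2$, with a sign that depends on the wave. In Theorem \ref{T1} it moves at order $\lambda$. The coefficient is the friction exerted by the ambient particles that the wave deflects. Trapped particles do not contribute to it, and its sign is the same for every wave. Momentum balances of this kind were used formally by Dupree \cite{dupree} and Hutchinson \cite{hutch21}.

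An electron hole with immobile ions reflects nothing, so we move the kernel with the transverse wave number instead. A virial identity shows that the coefficient of $k^2$ is always negative. Hutchinson \cite{hutch18} computed growth rates numerically under the approximation that the mode is a rigid shift. We use the shift only as a test function. For moving holes the dispersion operator is not symmetric, and we count eigenvalues modulo two as in \cite{lin-water}. The count requires a positivity inequality for even functions (Lemma \ref{L-even}). The averaging used in its proof was suggested by the interpolation curve of Delgadino, Yan and Yao \cite{dyy}.

Theorem \ref{T3} follows the bootstrap scheme of Guo and Strauss \cite{gs1}. The particle flow may separate orbits faster than the mode grows, a difficulty that was overcome for periodic waves in \cite{lin05}. We handle it by estimating the nonlinear error with a power $1+\alpha$, for small $\alpha>0$, instead of the power two.

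Section 2 describes the particle orbits and defines $\A^\lambda$, and Section 3 locates its essential spectrum. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 4, 5 and 6.

\section{Formulation for linear instability}

We work in the frame of the wave, in which $f^0_s$ tends to $\mu_s(|v+c|^2/2)$. The index $s$ is dropped, and a bare $\sum$ runs over the species. Let
\[
D=v\cdot\nabla_x-a\nabla\phi\cdot\nabla_v,
\]
and let $Z_t=(X_t,V_t)$ be its flow. The flow is $C^1$ and symplectic, and it preserves $f^0$ and $e=|v|^2/2+a\phi$. In particular $\langle V_t\rangle$ is comparable to $\jv$, uniformly in $t$.

\begin{lemma}\label{L-orbits}
(a) The limits $V^\pm=\lim_{t\to\pm\infty}X_t/t$ exist. The set $\mathcal S=\{V^+\neq0\}$ is open and invariant, and on it $V_t\to V^+$, $|V^+|^2=2e$ and $f^0=\mu(|V^++c|^2/2)$. The corresponding statements hold for $V^-$.

(b) Let $d\geq2$, or let both signs of charge be present. Then $c=0$, and for some species $0\neq V^+\neq V^-$ on a nonempty open set.

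(c) If $c=0$, and $d=1$ or the wave is $O(d)$-invariant, then $f^0$ is even in $v$.
\end{lemma}

\begin{proof}
(a) For $r=|X_t|$ we have $\ddot r\geq-C/r^2$, so $\dot r^2/2-C/r$ is nondecreasing while $\dot r>0$. Suppose that at some time $\dot r>0$ and $\dot r^2/2>C/r$, which is an open condition. Then $r$ grows linearly, the force is integrable in time, and $V_t$ has a nonzero limit. The value of $f^0$ follows from (\ref{decay}). If there is no such time, then $\dot r\leq(2C/r)^{1/2}$ always, and $X_t/t\to0$.

(b) On an orbit with $V^\pm\neq0$, part (a) and $\mu'<0$ give $|V^+|=|V^-|$ and $|V^++c|=|V^-+c|$. Hence
\begin{equation}\label{cV}
c\cdot(V^+-V^-)=0 .
\end{equation}
If $d=1$, then $\max a\phi>0$ for some species. By Sard's theorem there is an interval of regular values of $a\phi$ in $(0,\max a\phi)$. Particles arriving with these energies are reflected, so $V^+=-V^-\neq0$, and $c=0$.

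If $d\geq2$, start at $(x,R\omega)$ with $|\omega|=1$ and $R$ large. Then $|V_t-R\omega|\leq C/R$ for all $t$. By dominated convergence,
\[
R\,(V^+-V^-)\to-a\int_\R\nabla\phi(x+t\omega)\,dt\qquad(R\to\infty),
\]
locally uniformly. An integrable function whose line integrals all vanish is zero. So $V^+\neq V^-$ on a nonempty open set, and (\ref{cV}) gives $c\cdot\nabla\phi\equiv0$, whence $c=0$.

(c) The function $f^0(x,v)-f^0(x,-v)$ is constant on orbits and tends to zero as $|x|\to\infty$. It is bounded by $C|v|$ if $d=1$, and by $C|\dot r|$ in the $O(d)$-invariant case. On each orbit either this bound has infimum zero or the orbit is unbounded. So the function vanishes.
\end{proof}

In the rest of this section and in Sections 3, 4 and 6, we assume that $c=0$ and that $f^0$ is even in $v$. Let $\G$ be the closure of $\nabla C_c^\infty$ in $L^2$, and let $\Pi$ be the orthogonal projection onto $\G$. For $E\in\G$ we have $\|\nabla E\|_2=\|\dv E\|_2$. The linearized system for the perturbations $g$ and $E\in\G$ of the distribution and the electric field is
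\begin{equation}\label{lin}
\partial_tg+Dg=-aE\cdot\nabla_vf^0,\qquad\dv E=\rho[g]:=\sum q\int g\,dv .
\end{equation}
Write $j[g]=\sum q\int vg\,dv$. For $\re\lambda>0$ define
\begin{gather}
g^\lambda=-a(\lambda+D)^{-1}(E\cdot\nabla_vf^0)=-a\int_0^\infty\ee^{-\lambda t}(E\cdot\nabla_vf^0)\circ Z_{-t}\,dt,\notag\\
\A^\lambda E=E+\K^\lambda E,\qquad\K^\lambda E=\lambda^{-1}\Pi\,j[g^\lambda].\label{A}
\end{gather}
Then $\|\jv^Ng^\lambda\|_2\leq C_N\|E\|_2/\re\lambda$. Integrating the equation for $g^\lambda$ in $v$ gives $\lambda\rho[g^\lambda]+\dv j[g^\lambda]=0$, that is,
\begin{equation}\label{divA}
\dv\A^\lambda E=\dv E-\rho[g^\lambda].
\end{equation}
Thus $\ee^{\lambda t}(g^\lambda,E)$ solves (\ref{lin}) exactly when $\A^\lambda E=0$. For real $\varphi,\psi\in H^1$ and $\lambda>0$, (\ref{divA}) gives
\begin{equation}\label{form}
(\A^\lambda\nabla\varphi,\nabla\psi)=\int\nabla\varphi\cdot\nabla\psi-\sum qa\iint\psi\,(\lambda+D)^{-1}(\nabla\varphi\cdot\nabla_vf^0).
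\end{equation}
These definitions, and Sections 3 and 6, apply equally on $\R\times(\R/\frac{2\pi}k\mathbf Z)$, with decay in $x_1$.

\section{Properties of the operator $\A^\lambda$}

We first record how to compare a function along two flows.

\begin{lemma}\label{L-comp}
Let $(X^i,V^i)$, $i=1,2$, be measure preserving homeomorphisms of phase space, with $\langle V^i\rangle$ comparable to $\jv$. For $u\in H^1$ and any measurable set $\Omega$,
\[
\bigl\|\jv^{-d}\bigl(u(X^1)-u(X^2)\bigr)\bigr\|_{L^2(\Omega)}\leq C\min\bigl\{1,\sup_\Omega|X^1-X^2|\bigr\}\|u\|_{H^1}.
\]
\end{lemma}

\begin{proof}
A change of variables gives $\|\jv^{-d}h(X^i)\|_2\leq C\|h\|_2$ for all $h\in L^2$. Apply this to $h=u$, and to the maximal function $h$ of $|\nabla u|$. For the latter, $|u(x)-u(y)|\leq C|x-y|(h(x)+h(y))$ for $x,y$ outside a null set (\cite{bh}).
\end{proof}

\begin{lemma}\label{L-sym}
The operator $\K^\lambda$ on $\G$ is analytic in $\re\lambda>0$, and
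\begin{equation}\label{Kbound}
\|\K^\lambda\|\leq\frac{C}{|\lambda|\re\lambda}.
\end{equation}
It is self-adjoint when $\lambda>0$.
\end{lemma}

\begin{proof}
Only the symmetry needs proof. Let $\{h,f\}=\nabla_xh\cdot\nabla_vf-\nabla_vh\cdot\nabla_xf$, and let $\varphi,\psi\in C_c^\infty$. Since $Z_t$ is symplectic and preserves $f^0$,
\[
\iint\psi(X_t)\{\varphi,f^0\}=-\iint\varphi\,\{\psi,f^0\}\circ Z_t=-\iint\varphi(X_{-t})\{\psi,f^0\}.
\]
The substitution $v\to-v$ turns the last expression into $\iint\varphi(X_t)\{\psi,f^0\}$. Now multiply by $\ee^{-\lambda t}$, integrate, and use (\ref{form}).
\end{proof}

Let $\A_\infty^\lambda=I+\K_\infty^\lambda$ be the operator (\ref{A}) for the ambient state. It is the Fourier multiplier
\[
\varepsilon(\lambda,\zeta)=1+\sum\frac{q^2}m\int\frac{|\mu'|\,(v\cdot\zeta/|\zeta|)^2}{\lambda^2+(v\cdot\zeta)^2}\,dv .
\]
For $\lambda>0$ we have $\varepsilon\geq1$. Since $2\lambda/(\lambda^2+y^2)=(\lambda+iy)^{-1}+(\lambda-iy)^{-1}$, we also have $\re(\lambda\varepsilon)\geq\re\lambda$. So $\A_\infty^\lambda$ is invertible for $\re\lambda>0$.

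\begin{proposition}\label{P-ess}
The operator $\A^\lambda-\A_\infty^\lambda$ is compact. Consequently $\sigma_{\rm ess}(\A^\lambda)\subset[1,\infty)$ for $\lambda>0$, and $(\A^\lambda)^{-1}$ is meromorphic in $\re\lambda>0$, with finitely many poles in each half plane $\re\lambda\geq\epsilon>0$.
\end{proposition}

\begin{proof}
By (\ref{divA}), $\mathcal C=\K^\lambda-\K^\lambda_\infty$ is bounded from $\G$ to $\G\cap H^1$. It suffices to show that $\mathcal C^*$ is compact from $\G\cap H^1$ to $\G$, because then $\mathcal C^*\mathcal C$ is compact. We have
\begin{gather*}
\mathcal C^*u=-\bar\lambda^{-1}\Pi\sum qa\int_0^\infty\ee^{-\bar\lambda t}J_tu\,dt,\\
J_tu=\int\bigl[(V_t\cdot u(X_t))\nabla_vf^0-(v\cdot u(x+tv))\nabla_v\mu\bigr]dv,
\end{gather*}
and $\|J_tu\|_2\leq C\|u\|_2$. Let $u_n\rightharpoonup0$ in $H^1$, and fix $t$. The velocities $|v|>R$ contribute uniformly little to $\|J_tu_n\|_2$ when $R$ is large. On $\{|v|\leq R,\ |x|\geq R'\}$ the differences $\nabla_v(f^0-\mu)$ and $Z_t-(x+tv,v)$ tend to zero uniformly as $R'\to\infty$. By Lemma \ref{L-comp} this region also contributes uniformly little. The remaining region involves $u_n$ only on a bounded set, where $u_n\to0$ in $L^2$. Hence $J_tu_n\to0$, and $\mathcal C^*u_n\to0$ by dominated convergence.

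The other assertions follow from Weyl's theorem, the analytic Fredholm theorem and (\ref{Kbound}).
\end{proof}

\section{Moving kernel and proof of Theorem \ref{T1}}

On $\mathcal S$ let $T=\sup\{t:|X_t|\leq1+\inf_r|X_r|\}$. This measurable function is finite, and $T\circ Z_t=T-t$. So each orbit in $\mathcal S$ spends unit time in $\mathcal S_0=\{0\leq T<1\}$, and
\begin{equation}\label{unfold}
\iint_{\mathcal S}h=\iint_{\mathcal S_0}\int_\R h\circ Z_t\,dt\qquad\text{for }h\in L^1 .
\end{equation}

\begin{lemma}\label{L-moving}
We have
\begin{equation}\label{moving}
\lim_{\lambda\to0+}\frac1\lambda\sum_{i=1}^d(\A^\lambda\nabla\partial_i\phi,\nabla\partial_i\phi)=-\Gamma,
\end{equation}
where
\[
\Gamma=\sum m\iint_{\mathcal S_0}|\mu'(e)|\;V^+\cdot(V^+-V^-).
\]
Under the hypotheses of Theorem \ref{T1}, $\Gamma>0$.
\end{lemma}

Theorem \ref{T1} follows quickly from this formula.

\begin{proof}[Proof of Theorem \ref{T1}]
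By Lemma \ref{L-orbits}, $c=0$, and $f^0$ is even in $v$ in all the cases where instability is claimed. By Lemma \ref{L-sym}, the function $\nu(\lambda)=\min\sigma(\A^\lambda)$ is continuous on $(0,\infty)$ and tends to $1$ at infinity. By Lemma \ref{L-moving} it is negative for small $\lambda$. So $\nu(\lambda)=0$ for some $\lambda>0$, and by Proposition \ref{P-ess} zero is then an eigenvalue of $\A^\lambda$. An eigenvector $E$ lies in $H^1$ by (\ref{divA}), and $\ee^{\lambda t}(g^\lambda,E)$ is the required solution.
\end{proof}

\begin{remark}
For $d=1$ only reflected particles contribute to $\Gamma$. There are two reflected orbits for almost every energy in $(0,\sup a\phi)$, so
\[
\Gamma=-8\sum m\int_0^{\sup a\phi}e\,\mu'(e)\,de .
\]
Thus $\Gamma$ depends on the wave only through the extreme values of $\phi$. The monotonicity of $\mu$ is essential for its sign. This agrees with the prediction in \cite{hutch21} that slow electron holes persist only when the ion distribution has two humps.
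\end{remark}

\begin{proof}[Proof of Lemma \ref{L-moving}]
Differentiating the steady equations in $x_i$ gives, in the sense of distributions,
\[
D\,\partial_if^0=a\nabla\partial_i\phi\cdot\nabla_vf^0,\qquad-\Delta\partial_i\phi=\rho[\partial_if^0].
\]
Insert these in (\ref{form}), and use $I-(\lambda+D)^{-1}D=\lambda(\lambda+D)^{-1}$ and $q\nabla\phi(X_t)=-m\dot V_t$. We obtain
\begin{align*}
\frac1\lambda\sum_i(\A^\lambda\nabla\partial_i\phi,\nabla\partial_i\phi)
&=\sum q\iint\nabla_xf^0\cdot\int_0^\infty\ee^{-\lambda t}\nabla\phi(X_t)\,dt\\
&=-\sum m\iint\nabla_xf^0\cdot\Bigl(\lambda\int_0^\infty\ee^{-\lambda t}V_t\,dt-v\Bigr).
\end{align*}
The term $\iint v\cdot\nabla_xf^0$ vanishes by (\ref{decay}). The average
\[
\lambda\int_0^\infty\ee^{-\lambda t}V_t\,dt=\lambda^2\int_0^\infty\ee^{-\lambda t}(X_t-x)\,dt
\]
is bounded by $C\jv$ and tends to $V^+$. By dominated convergence, the limit in (\ref{moving}) is $-\sum m\iint_{\mathcal S}V^+\cdot\nabla_xf^0$. On the open set $\mathcal S$ we have $f^0=\mu(e)$, hence $\nabla_xf^0\circ Z_t=|\mu'(e)|\dot V_t$. Now (\ref{unfold}) gives (\ref{moving}).

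On $\mathcal S$ either $V^-=0$ or $|V^-|=|V^+|$. In both cases $V^+\cdot(V^+-V^-)\geq\frac12|V^+-V^-|^2$. So $\Gamma>0$ by Lemma \ref{L-orbits}(b) and (\ref{unfold}).
\end{proof}

\section{Transverse perturbations and proof of Theorem \ref{T2}}

In this section $x,v\in\R$, $D=v\partial_x+\phi'\partial_v$, and function spaces are real. Extend $F$ to $e>0$ as the part of $f^0$ that is even in $v$:
\[
F(e)=M(c)\,\ee^{-e}\cosh(c\sqrt{2e}).
\]
Then $\phi''=n(\phi)-1$, where $n(\phi)=\int F(v^2/2-\phi)\,dv$ is $C^1$. Set
\[
L=-\partial_x^2+n'(\phi),\qquad n'(\phi)=-\int F'\,dv,\qquad\kappa^2=n'(0)=\re W(ic)>0 .
\]
The equation for $\phi$ gives $\phi''(0)<0$ and $\phi'/\phi\to-\kappa$ at $+\infty$. Since $L\phi'=0$ and $\phi'<0$ on $(0,\infty)$, the operator $L$ is nonnegative on odd functions, with kernel spanned by $\phi'$.

We need two elementary facts. First, $\re W(iy)=1-yb_0(y)=b_0'(y)$, where $b_0(y)=\ee^{-y^2/2}\int_0^y\ee^{t^2/2}dt$. Hence $\re W(iy)$ is even, and decreasing on $[0,c_*]$. Second, $-F'/F=1-c\tanh(cw)/w$ is nondecreasing in $e>0$. So $-F'$ changes sign at most once there, from negative to positive. Since $2\int_0^\infty(-F')(2e)^{-1/2}de=\kappa^2>0$, it follows that
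\begin{equation}\label{sign}
\int_0^\infty(-F'(e))\,r(e)\,\frac{de}{\sqrt{2e}}\geq0\quad\text{for bounded nondecreasing }r\geq0 .
\end{equation}

Let $(\cdot,\cdot)_\gamma$ be the $L^2(dt)$ product on an orbit $\gamma$. Let $d\gamma$ denote $de$, summed over the orbits of energy $e$, so that $dx\,dv=dt\,d\gamma$. The passing orbits ($e>0$) are labelled by $w\in\R\setminus\{0\}$, and $d\gamma=|w|\,dw$. Write $\partial_vf^0=vf_e$. Thus $f_e=F'(e)$ on trapped orbits and $f_e=M'(w+c)/w$ on passing ones.

For a mode $\ee^{\lambda t+ikx_2}(g,\varphi)$, the linearized equations are
\[
(\lambda+ikv_2+D)g=(ikv_2f^0\varphi-f_eD\varphi)M(v_2),\qquad(k^2-\partial_x^2)\varphi+\iint g\,dv\,dv_2=0 .
\]
Solve the first along characteristics and integrate in $v_2$. The second becomes $\B^\lambda\varphi=0$, where
\begin{equation}\label{B}
\B^\lambda\varphi=(k^2-\partial_x^2)\varphi+\int\!\!\int_0^\infty\ee^{-\lambda t-k^2t^2/2}\,\ee^{-tD}\bigl(k^2tf^0\varphi-f_eD\varphi\bigr)\,dt\,dv .
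\end{equation}
With $\phi$ replaced by zero, (\ref{B}) is the Fourier multiplier $\B^\lambda_\infty$ with symbol
\begin{equation}\label{Bsymbol}
K^2+W\bigl((\lambda-ic\zeta)/K\bigr),\qquad K=(k^2+\zeta^2)^{1/2}.
\end{equation}

\begin{lemma}\label{L-B}
Fix $k>0$. The operators $\B^\lambda,\B_\infty^\lambda:H^1\to H^{-1}$ are norm continuous in $\lambda\in[0,\infty)$, and tend to $k^2-\partial_x^2$ as $\lambda\to\infty$. Moreover $\B^\lambda_\infty$ is invertible, $\B^\lambda-\B^\lambda_\infty$ is compact, and $\ker\B^\lambda\subset H^2$.
\end{lemma}

\begin{proof}
Pair the integral in (\ref{B}) with $\chi$. The trapped region is $|v|<\sqrt{2\phi}$. It contributes at most $C\|\varphi\|_{H^1}\|\phi^{1/4}\chi\|_2$, so its contribution is compact. On a passing orbit $dt=dx/|v|$ and $|w|\leq|v|\leq C\langle w\rangle$. Hence
\begin{equation}\label{orbitbound}
\|\chi\|_\gamma^2\leq|w|^{-1}\|\chi\|_2^2,\qquad\|D\varphi\|_\gamma^2\leq C\langle w\rangle\|\varphi'\|_2^2 .
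\end{equation}
Since $|f_e|\,d\gamma=|M'(w+c)|\,dw$, the integrals in $w$ and $t$ converge absolutely and are bounded by $C\|\varphi\|_{H^1}\|\chi\|_2$. This gives the continuity, the limit and the $H^2$ regularity.

For fixed $w$ and $t$, both $v-w$ and $X_t-x-wt$ tend to zero as $|x|\to\infty$. So the maps sending $\chi$ to $\chi(X_t)-\chi(x+wt)$ and to $\chi(X_t)/|v|-\chi(x+wt)/|w|$ are compact from $H^1$ to $L^2$. Dominated convergence shows that $\B^\lambda-\B_\infty^\lambda$ is compact.

For $\re z>0$ we have $W(z)=\int v^2M(v)(z^2+v^2)^{-1}dv$, so $\re(zW(z))>0$. Thus (\ref{Bsymbol}) does not vanish if $\lambda>0$. If $\lambda=0$, its real part is at least $K^2+\kappa^2$. Since $|W|\leq1$, $\B_\infty^\lambda$ is invertible.
\end{proof}

Let $W_k=W(D/k)=\int_0^\infty k^2t\,\ee^{-k^2t^2/2}\ee^{-tD}dt$, which is a contraction on each orbit. At $\lambda=0$, an integration by parts in $t$ gives
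\[
\langle\B^0\varphi,\chi\rangle=\int(\varphi'\chi'+k^2\varphi\chi)+\int\bigl[(f^0+f_e)(W_k\varphi,\chi)_\gamma-f_e(\varphi,\chi)_\gamma\bigr]d\gamma .
\]
The map $v\to-v$ exchanges $W_k$ with $W_k^*$. It exchanges the orbits $\pm w$ and fixes the trapped orbits. So, with $G=F+F'$, the symmetric and antisymmetric parts of $\B^0$ are
\begin{align}
\langle S_k\varphi,\chi\rangle&=\langle(L+k^2)\varphi,\chi\rangle+\int G\,(W_k\varphi,\chi)_\gamma\,d\gamma,\label{S}\\
\langle T_k\varphi,\chi\rangle&=-\frac c2\int_\R\sgn(w)M(w+c)\bigl((W_k-W_k^*)\varphi,\chi\bigr)_\gamma\,dw .\label{T}
\end{align}
The map $x\to-x$ fixes every orbit and also exchanges $W_k$ with $W_k^*$. Hence $S_k$ preserves parity in $x$, while $T_k$ reverses it.

The next lemma is the moving kernel formula in $k$. It does not use (a), (b) or (c).

\begin{lemma}\label{L-tension}
There is $\tau\geq2\|\phi'\|_2^2$ such that, as $k\to0$,
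\[
\langle S_k\phi',\phi'\rangle=-\tau k^2+o(k^2),\qquad\|T_k\phi'\|_2=o(k).
\]
\end{lemma}

\begin{proof}
We have $\phi'=D\xi$, where $\xi=v-w$ on passing orbits and $\xi=v$ on trapped ones. Since $|\xi|\leq\min\{|v|,\sqrt{2\phi}\}$, the norms $\|\xi\|_\gamma$ are uniformly bounded. Also $\xi$ has mean zero on trapped orbits. On the imaginary axis $zW(z)$ and $z^2W(z)$ are bounded, and they tend to $0$ and $1$ at infinity. By the spectral theorem, on each orbit
\[
k^{-1}W_kD\xi\to0,\qquad k^{-1}W_k^*D\xi\to0,\qquad k^{-2}D^2W_k\xi\to\xi,
\]
with uniform bounds. The estimate for $T_k\phi'$ follows from (\ref{T}), (\ref{orbitbound}) and dominated convergence. The expansion for $S_k$ follows in the same way, with
\begin{equation}\label{tau}
\tau=\iint(F+F')\,\xi^2\,dv\,dx-\|\phi'\|_2^2 .
\end{equation}

To evaluate this, fix $x$ and take $v>0$, so that $dv=de/v$ and $v^2=2(e+\phi)$. Then
\[
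\frac{\xi^2}v=2\xi-\frac{2\phi}v+\frac{2\max\{-e,0\}}v .
\]
The pressure $p(\phi)=2\int Fv\,de$ satisfies $p'=n$. Hence $2\int F\xi\,de=p(\phi)-p(0)=\frac12\phi'^2+\phi$. Since $F\geq0$,
\[
\int_\R F\xi^2\,dv\geq\phi'^2+2\phi-2\phi(1+\phi''),\qquad\text{so}\qquad\iint F\xi^2\geq3\|\phi'\|_2^2 .
\]
Next, integration by parts gives $2\int F'\xi\,de=1-n=-\phi''$. Also $\xi^2/v=\xi$ for $e<0$, and $\xi^2/v=\xi-\xi w/v$ for $e>0$. Therefore
\[
\int_\R F'\xi^2\,dv=-\phi''+2\int_0^\infty(-F')\,\frac{2\phi\,w^2}{v(v+w)}\,\frac{de}w .
\]
The ratio $w/v$ increases with $e$, so the last integral is nonnegative by (\ref{sign}). Thus $\iint F'\xi^2\geq0$, and (\ref{tau}) gives $\tau\geq2\|\phi'\|_2^2$.
\end{proof}

Let $\bar\varphi$ be the time average of $\varphi$ over a trapped orbit, and put
\[
\mathcal H(\varphi)=\langle L\varphi,\varphi\rangle+\iint_{e<0}G\,\bar\varphi^2\,dv\,dx .
\]

\begin{lemma}\label{L-limit}
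As $k\to0$, $\langle S_k\varphi,\varphi\rangle\geq\mathcal H(\varphi)-o(1)\|\varphi\|_2^2$, uniformly in $\varphi\in H^1$.
\end{lemma}

\begin{proof}
The layer $-\eta<e<0$ has width $O(\sqrt\eta)$ in $v$, so it contributes $O(\sqrt\eta)\|\varphi\|_2^2$ to the integrals containing $G$. For $e\leq-\eta$ the periods are bounded. Hence $W_k$ converges to the time average in operator norm, uniformly over these orbits.

Now fix a passing orbit $X(t)$ with $X(0)=0$. Then $X(t)-wt$ is bounded. If $\Psi'=\varphi$, we have
\[
\varphi(X)-\varphi(wt)=\frac1w\frac d{dt}\bigl[\Psi(X)-\Psi(wt)\bigr]+\Bigl(1-\frac{\dot X}w\Bigr)\varphi(X).
\]
The bracket has $L^2$ norm at most $C_w\|\varphi\|_2$, and the last term has $L^1$ norm at most $C_w\|\varphi\|_2$. Moreover $\|W_kD\|_{L^2\to L^2}\leq Ck$ and $\|W_k\|_{L^1\to L^2}\leq C\sqrt k$, and likewise for $W_k^*$. So $(W_k\varphi,\varphi)_\gamma$ differs from its value on the free orbit by at most $C_w\sqrt k\,\|\varphi\|_2^2$. By (\ref{orbitbound}) and dominated convergence, we may replace all passing orbits in (\ref{S}) by free ones, with an error $o(1)\|\varphi\|_2^2$. By (\ref{Bsymbol}) the resulting term has the symbol $\re W(ic\zeta/K)-\kappa^2\geq0$.
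\end{proof}

\begin{lemma}\label{L-even}
Under condition (b) or (c), $\mathcal H(\varphi)>0$ for every even $\varphi\in H^1\setminus\{0\}$.
\end{lemma}

\begin{proof}
We work on $x>0$. In case (b) put $b=0$ and $\omega=\phi^{-1/2}$. In case (c) put $b=\max\{1-c^2,\frac45\}F(0)$ and $\omega=1$. In both cases $G\geq F'+b\geq0$ for $e<0$. Hence
\begin{equation}\label{H1}
\mathcal H(\varphi)\geq\int(\varphi'^2+U\varphi^2)\,dx-\iint_{e<0}(F'+b)(\varphi-\bar\varphi)^2,
\end{equation}
where, with $v=\sqrt{2(e+\phi)}$,
\[
U=n'(\phi)+\int_{e<0}(F'+b)\,dv=2\int_0^\infty\frac{-F'}v\,de+2b\sqrt{2\phi}.
\]
Let $y(x)=\int_0^x\omega$ and $\ell=y/\omega$. We claim that

(i) $U/\omega$ is nonnegative and nonincreasing in $x$;

(ii) $v\omega$ is nonincreasing in $x$ for each fixed $e<0$;

(iii) $1+\ell'>0$.

In case (b), (iii) is the assumed inequality, and (ii) holds because $(v\omega)^2=2+2e/\phi$. For (i), note that $\sqrt{2\phi}\,U$ vanishes at $\phi=0$, and that by (\ref{sign})
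\[
\partial_\phi\bigl(\sqrt{2\phi}\,U\bigr)=\frac2{\sqrt{2\phi}}\int_0^\infty(-F')\Bigl(\frac wv\Bigr)^3\frac{de}w\geq0 .
\]
In case (c), (ii) and (iii) are clear. For $e>0$,
\[
\frac{-F'}{F(0)}=\ee^{-w^2/2}\sum_{i\geq0}\beta_i\frac{(w^2/2)^i}{i!},\qquad\beta_i=\frac{c^{2i}}{(2i-1)!!}\Bigl(1-\frac{c^2}{2i+1}\Bigr).
\]
Since $c^2<2$, we have $\beta_0=1-c^2$, $\beta_1\leq\frac34$, $\beta_2\leq\frac45$, and $\beta_i\leq\frac8{15}$ for $i\geq3$. So $-F'\leq b$. As $\int_0^\infty v^{-3}de=(2\phi)^{-1/2}$, this gives $\partial_\phi U\geq0$. Since $U=\kappa^2$ at $\phi=0$, (i) follows.

Now define
\[
h(x)=\frac1{y(x)}\int_0^x\varphi\,\omega,\qquad\psi=\varphi-h=\ell h' .
\]
Since $\omega$ is nondecreasing, $h$ is bounded by the maximal function of $\varphi$, so $h\in L^2$. At infinity $\ell$ is bounded below, because $\ell\to2/\kappa$ in case (b) and $\ell=x$ in case (c). Near zero $\ell\sim x$ and $|\psi|\leq\int_0^x|\varphi'|$. Hence $h\in H^1$ by Hardy's inequality, $\psi\in H_0^1(0,\infty)$, and $\ell h'^2=\psi^2/\ell$ vanishes at both ends. For any constant $C_0$, direct differentiation gives
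\begin{align}
\varphi'^2-\psi'^2&=(\ell h'^2)'+(1+\ell')h'^2,\label{id1}\\
(\varphi-C_0)^2-\psi^2&=\omega^{-1}\bigl(y\,(h-C_0)^2\bigr)'.\label{id2}
\end{align}
By (\ref{id2}) with $C_0=0$ and (i), we get $\int U\varphi^2\geq\int U\psi^2$. On a trapped orbit with turning point $x_*$, take $C_0=h(x_*)$. The mean minimizes the mean square deviation, so
\[
\int_0^{x_*}\bigl[(\varphi-\bar\varphi)^2-\psi^2\bigr]\frac{dx}v\leq\int_0^{x_*}\frac{\bigl(y\,(h-C_0)^2\bigr)'}{v\omega}\,dx\leq0 .
\]
The last step is an integration by parts using (ii). The boundary term at $x_*$ vanishes because $v$ is of order $(x_*-x)^{1/2}$. Inserting these inequalities and (\ref{id1}) in (\ref{H1}), we find
\[
\mathcal H(\varphi)\geq\int\bigl(\psi'^2+n'(\phi)\psi^2\bigr)+\int(1+\ell')h'^2 .
\]
The first integral is nonnegative, since $L\geq0$ on odd functions. The second is positive unless $h=0$, in which case $\varphi=0$.
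\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In case (a), $f^0$ is even in $v$, so $\B^\lambda$ is symmetric for all $\lambda\geq0$. It is a compact perturbation of the coercive operator $\B_\infty^\lambda$. For small $k$, the infimum of its form on the unit sphere of $H^1$ is negative at $\lambda=0$ by Lemma \ref{L-tension}, and positive for large $\lambda$. At some $\lambda>0$ the infimum is zero, and it is attained on a kernel element.

Now assume (b) or (c). If an operator of the form identity plus compact is invertible, its Leray--Schauder index is $(-1)^N$, where $N$ counts its negative eigenvalues with algebraic multiplicity. The index is constant along continuous paths of such invertible operators. By Lemma \ref{L-B}, $(\B_\infty^\lambda)^{-1}\B^\lambda$ has index $+1$ for large $\lambda$. It therefore suffices to show that, for small $k$, it is invertible with index $-1$ at $\lambda=0$.

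The form $\mathcal H$ is a compact perturbation of $\int(\varphi'^2+\kappa^2\varphi^2)$. On odd functions it is the form of $L$, because $\bar\varphi=0$. By Lemma \ref{L-even}, $\mathcal H$ is thus coercive in $H^1$ on the even functions, and on the space $Y$ of odd functions orthogonal to $\phi'$. By Lemma \ref{L-limit} the same holds for $S_k$, uniformly for small $k$.

For $0\leq\theta\leq1$ consider the equation $(S_k+\theta T_k)\varphi=0$. Eliminating the even part of $\varphi$ leaves $\Sigma_\theta\varphi_{\rm odd}=0$, where
\[
\Sigma_\theta=S_k+\theta^2\,T_k^*\,(S_k|_{\rm even})^{-1}T_k
\]
acts on odd functions. This symmetric operator is positive on the hyperplane $Y$. By Lemma \ref{L-tension},
\[
\langle\Sigma_\theta\phi',\phi'\rangle=-\tau k^2+o(k^2)<0 .
\]
A nonzero kernel element would span with $\phi'$ a plane on which the form is nonpositive, and this plane would meet $Y$. So $S_k+\theta T_k$ is injective.

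Deform $\B^0_\infty$ in the same way, multiplying its antisymmetric part by $\theta$. It stays coercive, and it differs from $S_k+\theta T_k$ by a compact operator. So the index may be computed at $\theta=0$. There both operators are symmetric, and $S_k$ has exactly one negative direction. The index is $-1$.
\end{proof}

\section{Nonlinear instability}

Write $f=f^0+g$ and $-\nabla\Phi=-\nabla\phi+E$ with $E\in\G$. Then $f$ is transported by the total field, and
\begin{equation}\label{ampere}
\partial_tE=-\Pi j[g],\qquad\dv E=\rho[g].
\end{equation}
Fix $N>d+1$ and put $|g|_r=\|\jv^Ng\|_{L^r}$. Let $Z(s)$ be the perturbed trajectory that passes through $z=(x,v)$ at time $t$. Differentiating $f^0(Z(s))$ gives
\begin{equation}\label{duhamel}
g(t,z)=g(0,Z(0))-a\int_0^t(E(s)\cdot\nabla_vf^0)(Z(s))\,ds .
\end{equation}
Along the trajectory $|\dot e|\leq C|E||v|$. So as long as $\int_0^t\|E\|_\infty\leq1$, the weight $\jv$ changes by a bounded factor, and
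\begin{equation}\label{gbound}
|g(t)|_r\leq C|g(0)|_r+C\int_0^t\|E(s)\|_r\,ds,\qquad r=2,\infty,
\end{equation}
with $C$ independent of $t$. We also use the standard elliptic estimates, for $E\in\G$ and $\rho=\dv E$,
\begin{align}
\|E\|_\infty&\leq\epsilon\|\rho\|_\infty+C_\epsilon\|E\|_2,\label{ell1}\\
\|\nabla E\|_\infty&\leq C\|E\|_2+C(1+\|\rho\|_\infty)\log(2+\|\nabla\rho\|_\infty).\label{ell2}
\end{align}

\begin{lemma}\label{L-exist}
The data in Theorem \ref{T3} generate a $C^1$ solution, which can be continued as long as $\|E\|_2+|g|_2+|g|_\infty$ stays bounded.
\end{lemma}

\begin{proof}
We adapt the usual iteration (\cite{rein}). Transport $f^n$ by $-\nabla\phi+E^n$, and define $E^{n+1}$ from $g^n$ by the first equation in (\ref{ampere}). The second then follows from the continuity equation. By (\ref{gbound}) and (\ref{ell1}), $E^n$ and $\jv^Ng^n$ are bounded in $L^2\cap L^\infty$ for a time that depends only on the stated norms. On that interval, (\ref{ell2}) shows that $y_n=\log(2+|\nabla f^n|_\infty)$ satisfies $y_{n+1}(t)\leq C+C\int_0^ty_n$. So the $y_n$ are uniformly bounded. It follows that
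\[
|g^{n+1}-g^n|_2\leq C\int_0^t\|E^{n+1}-E^n\|_2,\qquad\|E^{n+1}-E^n\|_2\leq C\int_0^t|g^n-g^{n-1}|_2,
\]
and the iteration converges. In the limit $\rho$ is Lipschitz, so the field, the flow and $f$ are $C^1$.
\end{proof}

By (\ref{A}), $\K^\lambda$ is the Laplace transform of the operator-valued function
\[
K(t)E=\int_0^t\Pi j\bigl[-a(E\cdot\nabla_vf^0)\circ Z_{-r}\bigr]\,dr,
\]
which is Lipschitz in operator norm. Let $R(t)$ be its Volterra resolvent, defined by $R+K+K*R=0$. The Laplace transform of $R$ is $(\A^\lambda)^{-1}-I$.

\begin{lemma}\label{L-growth}
There are $\lambda_*>0$ and an integer $n\geq0$ such that $\|R(t)\|\leq Cp(t)$, where $p(t)=(1+t)^n\ee^{\lambda_*t}$. Moreover $\|R(t_l)E_*\|_2\geq c_0p(t_l)$ for some real $E_*\in\nabla C_c^\infty$, some $c_0>0$ and some sequence $t_l\to\infty$.
\end{lemma}

\begin{proof}
By Theorem \ref{T1} or \ref{T2}, $(\A^\lambda)^{-1}$ has a pole in $\re\lambda>0$. By Proposition \ref{P-ess} there are finitely many poles of maximal real part $\lambda_*$. Among these, let $\lambda_*+i\omega_j$ be the ones of the highest order $n+1$. The transform of $R+K$ is $(\K^\lambda)^2(\A^\lambda)^{-1}$, which is $O(|\lambda|^{-2})$ at infinity in $\re\lambda\geq\epsilon$ by (\ref{Kbound}). Shifting the inversion contour to the left of $\lambda_*$ gives
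\[
R(t)=t^n\ee^{\lambda_*t}\Bigl(\sum_j\ee^{i\omega_jt}R_j+o(1)\Bigr),\qquad R_j\neq0 .
\]
By density we may choose $E_*$ with $R_1E_*\neq0$. The trigonometric polynomial $\sum_j\ee^{i\omega_jt}R_jE_*$ then has positive mean square, which gives the $t_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\|R(t)E_*\|_2\leq C_0p(t)$. Put $\delta=\delta_l=\theta/p(t_l)$, where $\theta>0$ is small and independent of $l$, and let $m(t)=\delta p(t)$. Note that
\begin{equation}\label{m}
m(s)\leq m(t)\,\ee^{-\lambda_*(t-s)}\quad\text{and}\quad m(t)\leq\theta\qquad\text{for }s\leq t\leq t_l .
\end{equation}
The data have $\rho[g(0)]=0$ and $E(0)=0$. Also $g(0)=-\delta aE_*\cdot\nabla_vf^0+O(\delta^2)$ in $|\cdot|_2$ and $|\cdot|_\infty$. Consider the maximal interval in $[0,t_l]$ on which the solution exists and
\begin{equation}\label{boot}
\|E(t)\|_2\leq2C_0m(t),\qquad\int_0^t\|E\|_\infty\leq1 .
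\end{equation}
Constants below do not depend on $l$ or $\theta$. By (\ref{gbound}) and (\ref{m}),
\[
\sup_t\frac{\|\rho\|_\infty}{m}\leq C+C\sup_t\frac{\|E\|_\infty}{m}.
\]
Taking $\epsilon$ small in (\ref{ell1}), and using (\ref{gbound}) with $r=2$, we get
\begin{equation}\label{allbounds}
\|E(t)\|_\infty+\|E(t)\|_{H^1}+|g(t)|_2+|g(t)|_\infty\leq Cm(t).
\end{equation}

Let $\Lambda$ be a Lipschitz constant of the steady vector fields, and fix $\alpha\in(0,1)$ with $\alpha\Lambda<\lambda_*$. By Gronwall's inequality,
\[
|Z(s)-Z_{s-t}(z)|\leq Cm(t)\,\ee^{\Lambda(t-s)} .
\]
Lemma \ref{L-comp}, the bound on $\nabla^2f^0$ and the inequality $\min\{1,r\}\leq r^\alpha$ now give, for $u\in H^1$,
\begin{equation}\label{holder}
\bigl|(u\cdot\nabla_vf^0)(Z(s))-(u\cdot\nabla_vf^0)\circ Z_{s-t}\bigr|_2\leq Cm(t)^\alpha\ee^{\alpha\Lambda(t-s)}\|u\|_{H^1}.
\end{equation}
Compare (\ref{duhamel}) with
\[
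g^L(t)=-\delta a(E_*\cdot\nabla_vf^0)\circ Z_{-t}-a\int_0^t(E(s)\cdot\nabla_vf^0)\circ Z_{s-t}\,ds .
\]
Since $\alpha\Lambda<\lambda_*$, the estimates (\ref{m}), (\ref{allbounds}) and (\ref{holder}) yield
\[
|g(t)-g^L(t)|_2\leq Cm(t)^{1+\alpha}.
\]
Integrating (\ref{ampere}) in time, we obtain
\[
E+K*E=-\delta K(t)E_*+\mathcal N,\qquad\|\mathcal N(t)\|_2\leq Cm(t)^{1+\alpha}.
\]
Hence $E=\delta R(t)E_*+\mathcal N+R*\mathcal N$. As $\int_0^\infty p(r)\ee^{-(1+\alpha)\lambda_*r}dr<\infty$, it follows that
\begin{equation}\label{final}
\|E(t)-\delta R(t)E_*\|_2\leq Cm(t)^{1+\alpha}\leq C\theta^\alpha m(t).
\end{equation}

For small $\theta$, (\ref{allbounds}) and (\ref{final}) improve both inequalities in (\ref{boot}). By Lemma \ref{L-exist} the solution therefore reaches $t_l$, and $\|E(t_l)\|_2\geq c_0\theta/2$. Finally choose $T_0>0$ with $2C_0\ee^{-\lambda_*T_0}\leq c_0/4$. For large $l$ we have $\|E(t_l-T_0)\|_2\leq c_0\theta/4$, so (\ref{ampere}) gives
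\[
\int_{t_l-T_0}^{t_l}\|j[g]\|_2\,dt\geq c_0\theta/4 .
\]
Since $f^0$ is even in $v$, $j[g]$ is the total current. This proves the theorem.
\end{proof}

\section{Appendix}

We construct smooth spherically symmetric solitary waves in every dimension. For $d=1$ the construction is classical (\cite{bgk}). The three-dimensional modes of \cite{ng} alter the incoming particles as well, so they do not satisfy (\ref{decay}).

Take electrons with $q=-1$, $m=1$ and the standard Maxwellian $M_d$. Let the ions be immobile, or Maxwellian with unit charge, density and temperature. Put $\mathcal Q(\phi)=\ee^\phi-1$ in the first case and $\mathcal Q(\phi)=\ee^\phi-\ee^{-\phi}$ in the second.

\emph{The case $d=1$.} Let $H_0\geq0$ be smooth, bounded and positive exactly on $(-\infty,-1)$. Put
\[
H(e)=B\sqrt\eta\,H_0(e/\eta),\qquad\varrho(\phi)=\int H(v^2/2-\phi)\,dv,\qquad P(\phi)=\int_0^\phi\varrho .
\]
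Then $P(\eta y)=B\eta^2P_0(y)$ for a fixed function $P_0$. The electron distribution $\ee^\phi M-H(e)$ gives a steady state if $\phi''=\mathcal Q(\phi)-\varrho(\phi)$. Choose $B$ to be a regular value in the range of $\mathcal Q'(0)y^2/(2P_0(y))$ on $y>1$. Then $\mathcal Q'(0)y^2/2-BP_0(y)$ has a simple first positive zero. So for small $\eta$ there is an even homoclinic solution $\phi_0$, and $\phi_0/\eta$ converges as $\eta\to0$. The distribution is nonnegative because $H=O(\sqrt\eta)$. Moreover
\begin{equation}\label{app}
0<\int\bigl(P(\phi_0)+\phi_0'^2\bigr)dx<\int\varrho(\phi_0)\,dx,
\end{equation}
since the two integrals are of orders $\eta^2$ and $\eta$.

\emph{The case $d\geq2$.} We bend this wave into a shell of large radius $R$. Let $r=|x|$, $y=r-R$ and $J=|x\wedge v|^2/R^2$, and fix $y_0>0$ with $\phi_0(y_0)=\eta/2$. Choose smooth compactly supported functions $\chi_\sigma$, possibly changing sign and affine in $\sigma\in[0,1]$, with
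\[
\int_{\R^{d-1}}\chi_\sigma(|u|^2)\,du=1,\qquad\int_{\R^{d-1}}|u|^2\chi_\sigma(|u|^2)\,du=(d-1)\sigma .
\]
For the electrons take
\[
f=\ee^\phi M_d(v)-\mathbf 1_{\{|y|<y_0\}}\,H\bigl(\tfrac12|v|^2-\phi-\tfrac12J\bigr)\,\chi_\sigma(J).
\]
If $\phi$ is close to $\phi_0(y)$ and $R$ is large, the last term vanishes near $|y|=y_0$. Then $f$ is a smooth invariant of the flow. It is nonnegative for small $\eta$. The density of the last term is
\[
\varrho(\phi)+\frac{(d-1)y}R\bigl(\sigma\varrho'(\phi)-\varrho(\phi)\bigr)+O(R^{-2}).
\]

Solve $\Delta\phi=\mathcal Q(\phi)$ in the ball $y<-y_0$ with boundary value $\eta/2$. Continue the solution across the shell by the radial Poisson equation. For $y>y_0$ take the decaying solution of $\Delta\phi=\mathcal Q(\phi)$ with the same boundary value at $y_0$. Since $\mathcal Q'\geq1$ on $[0,\infty)$, the inner and outer solutions are unique and depend continuously on their boundary values. Together with their derivatives they are $O(\ee^{-|y|/2})$, uniformly in $R$. As $R\to\infty$, all three pieces converge to $\phi_0(y)$ in $C^1_{\rm loc}$, uniformly in $\sigma$.

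It remains to match the two negative one-sided derivatives at $y_0$. They agree exactly when $\mathcal E=\frac12\phi'^2-\int_0^\phi\mathcal Q+P(\phi)$ is continuous there. Now $\mathcal E$ is exponentially small at $r=0$ and vanishes at infinity. Integrating $\mathcal E'$ gives
\[
\mathcal E(y_0-)-\mathcal E(y_0+)=\frac{d-1}R\Bigl[\int\bigl(\sigma\varrho(\phi_0)-P(\phi_0)-\phi_0'^2\bigr)dy+o(1)\Bigr].
\]
By (\ref{app}) the left side, which is continuous in $\sigma$, vanishes for some $\sigma\in(0,1)$ when $R$ is large. The resulting solitary wave satisfies the hypotheses of Theorems \ref{T1} and \ref{T3}.

\end{document}
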